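\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\WW}{\mathbb W}
\newcommand{\TT}{\mathbb T}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bF}{\mathbf F}
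\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\Tp}{\mathsf T_p}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\rO}{\mathrm O}

\begin{document}

\title{Tate cycles mod $p$ and the Bloch--Kato conjecture for some orthogonal motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hilbert cusp form of parallel weight two over a real quadratic field, with central character trivial on the id\`eles of $\Q$. Assume that $\pi$ is neither CM nor a twist of its conjugate. We show that, for almost every inert prime $p$ in the sense of density, the Tate class over $\FF_p$ found by Tian and Xiao is the residue of a higher Chow cycle in characteristic zero. We deduce the rank part of the Bloch--Kato conjecture for the Asai motive of $\pi$ at its two near-central points, neither of which is critical. The method also bounds the Selmer groups of the standard motives of even orthogonal groups of any rank.
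\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Bloch--Kato conjecture \cite{BK} predicts that the Selmer group $H^1_f(\Q,W)$ of a pure motive of weight zero vanishes. For Artin motives this is the finiteness of class groups, and for many adjoint motives it follows from Galois deformation theory. Few other cases are known. In this paper we prove it for the Asai motives in the cohomology of Hilbert modular surfaces, using the Tate cycles that appear modulo inert primes.

Let $F$ be a real quadratic field, and let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_F)$ of parallel weight $2$ whose central character is trivial on $\A_\Q^\times$. Let $\rho_\pi$ be the attached $\ell$-adic representation, in the cohomological normalization, and let $\As(\rho_\pi)$ be its tensor induction to $\Gal_\Q$. Then
\[
W=\As(\rho_\pi)(1)
\]
is a four-dimensional orthogonal representation of weight zero. It occurs in $H^2(X_{\Qb},\Ql(1))$ for a Hilbert modular surface $X$. If $p$ is a good prime inert in $F$, then $\Frob_p$ has a fixed vector in $W$. Tian and Xiao \cite{TX} showed that, for general Satake parameters, this Tate class is a combination of Goren--Oort cycles, that is, of the supersingular lines in $X_{\overline\FF_p}$.

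They asked how their cycles are related to cycles in characteristic zero, with a view to bounding Selmer groups \cite[Remark 1.2(4)]{TX}. For general $\pi$ these Tate classes do not lift to divisors. Beilinson's conjectures predict instead that they are boundaries of elements of $\CH^2(X,1)$. Our first theorem proves this and draws the arithmetic consequence.

\begin{theorem}\label{T:Asai}
Assume that $\pi$ is not CM and is not a twist of its Galois conjugate. Let $\ell$ be an odd prime, unramified in $F$, such that $\pi$ is unramified above $\ell$.
\begin{enumerate}
\item For $p$ in a subset of density one of the primes inert in $F$, there is a class $\kappa_p\in H^1(\Q,W(1))$, coming from $\CH^2(X,1)\otimes\Ql$ for a Hilbert modular surface $X$, which lies in $H^1_f$ at every prime other than $p$. Its residue at $p$ is the class of a combination of Goren--Oort cycles, and spans $W^{\Frob_p=1}$.
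\item We have
\[
H^1_f(\Q,W)=0\qquad\text{and}\qquad \dim H^1_f(\Q,W(1))=1 .
\]
These dimensions equal the orders of vanishing of $L(W,s)$ at $s=1$ and $s=0$, as the Bloch--Kato conjecture predicts.
\end{enumerate}
\end{theorem}

There is no hypothesis of ordinarity, none on the residual representation, and none on the ramification of $\pi$ away from $\ell$. A version in arbitrary rank is given in Theorem~\ref{T:general}.

\begin{remark}
\begin{enumerate}
\item The passage from (1) to (2) is Flach's argument \cite{Flach}. On a product of two modular curves, he and Mildenhall \cite{Mil} built such classes from modular units on Hecke correspondences. Langer \cite{Langer} and H.~Wang \cite{Wang} carried this construction over to Hirzebruch--Zagier curves, obtaining results for forms that are base changes from $\Q$. These curves have no component along the forms of Theorem~\ref{T:Asai}, so a different source of classes is needed.

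\item Lei, Loeffler and Zerbes constructed an Euler system for $\As(\rho_\pi)$ \cite{LLZ}. Grossi, Loeffler and Zerbes \cite{GLZ} used it to prove cases of the Bloch--Kato conjecture at critical points. In parallel weight $2$ there is no critical point. To apply that Euler system to $W$, one would need the non-vanishing of an $\ell$-adic regulator, which is not known in general.

\item Adjoint Selmer groups of regular automorphic representations are treated in \cite{NT,AHTW}. In irregular weight, Calegari, Geraghty and Harris \cite{CGH} treat semistable modular abelian surfaces with endomorphism ring $\Z$, at large ordinary primes satisfying a genericity condition.

Let $E$ be an elliptic curve over $F$, without CM and not geometrically isogenous to its conjugate. It is modular by \cite{FLS}. The ten-dimensional adjoint representation of the abelian surface $A=\mathrm{Res}_{F/\Q}E$ is $\mathrm{Ind}_F^\Q(\mathrm{ad}^0\rho_E)\oplus W$. So Theorem~\ref{T:Asai} and \cite{NT} show that the adjoint Selmer group of $A$ vanishes at \emph{every} odd prime of good reduction.
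\end{enumerate}
\end{remark}

\subsection{The main theorem in higher rank}\label{S:setting}
Let $V_0$ be a positive definite quadratic space over $\Q$ of dimension $2k\geq4$. Assume that $F=\Q(\sqrt{(-1)^k\det V_0})$ is a quadratic field, and let $\chi$ be its character. Let $L_0\subset V_0$ be a lattice which is even and self-dual outside a finite set of primes $S$. Let $\pi$ be an automorphic representation of $\SO(V_0)(\A)$ which is trivial at infinity and has a vector fixed by $\SO(L_{0,r})$ for all $r\notin S$. The Satake parameters of $\pi$ lie in the $L$-group $\rO_{2k}$.

Let $\rho:\Gal_\Q\to\rO(W)=\rO_{2k}(\Ql)$ be a Galois representation attached to $\pi$. This means that $\rho$ is unramified at $r\notin S\cup\{\ell\}$, and that $\rho(\Frob_r)$ has the same characteristic polynomial as the Satake parameter of $\pi_r$. We assume:
\begin{itemize}
\item[(a)] the image of $\rho$ is Zariski dense in $\rO(W)$;
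\item[(b)] the partial standard $L$-function $L^S(s,\pi)$ does not vanish at $s=1$.
\end{itemize}
By \cite{JS}, condition (b) holds whenever $\pi$ has a cuspidal transfer to $\GL_{2k}$.

\begin{theorem}\label{T:general}
Under these assumptions, for any prime $\ell$, the localization map
\[
H^1_f(\Q,W)\longrightarrow H^1_f(\Q_\ell,W)/H^1_e(\Q_\ell,W)\ \oplus\bigoplus_{v\in S,\ v\neq\ell}H^1_f(\Q_v,W)
\]
is injective. Hence
\[
\dim H^1_f(\Q,W)\leq\dim D_{\mathrm{cris}}(W)^{\varphi=1}+\sum_{v\in S,\ v\ne \ell}\dim H^0(\Q_v,W).
\]
In particular $H^1_f(\Q,W)=0$ if no Euler factor of $W$ at a prime of $S\cup\{\ell\}$ has a pole at $s=0$.
\end{theorem}

\begin{remark}
We remove the local terms only for $k=2$, where the boundary of the Shimura variety is simple at every prime. We do not treat higher weights, or Asai motives of fields of degree greater than two. Nor do we construct the missing Tate cycles at primes with equal Satake parameters, which is another question of \cite{TX}.
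\end{remark}

\subsection{Overview of the proof}
Let $\cX$ be the integral model of the Shimura variety of a quadratic space of signature $(2k-2,2)$ with discriminant field $F$. At an inert prime $p$, the components $Y$ of the supersingular locus have codimension $k$ in $\cX$. A combination of them is the boundary of a higher Chow cycle on $\cX[1/p]$ exactly when it vanishes in $\CH^k(\cX)$. So we need relations in this Chow group.

Kudla's special cycles of codimension $k$ are the Fourier coefficients of a Siegel modular form $\bF$ of genus $k$ and weight $k$ with values in $\CH^k(\cX)$. This is a theorem of Howard and Madapusi \cite{HM}, which we extend over primes of arbitrary level. Now it is classical that the Hecke operator $T(p)$ kills the genus $k$ theta series of a rank $2k$ lattice when $\chi(p)=-1$. For the same reason it kills $\bF$ away from characteristic $p$. Our key result (Theorem~\ref{T:key}) computes what remains:
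\begin{equation}\label{E:intro}
\bF\,|\,T(p)=\sum_Y\theta_Y\cdot[Y].
\end{equation}
Here $\theta_Y$ is, up to rescaling, the theta series of the lattice of special endomorphisms at the generic point of $Y$.

The series $\theta_Y$ are themselves killed by $T(p)$, and the image of $T(p)$ is orthogonal to its kernel. Pairing \eqref{E:intro} with the theta lift of $\pi$ therefore gives a relation $\sum f(Y)[Y]=0$ in $\CH^k(\cX)$, where $f$ has a non-zero component along $\pi$. By \cite{TX} and its generalization by Xiao and Zhu \cite{XZ}, the same cycle is non-zero in the cohomology of the special fiber. The resulting higher Chow cycle is thus ramified at $p$.

\subsection*{Structure of the paper}
Section 2 collects what we need about orthogonal Shimura varieties and their supersingular loci. In Section 3 we define special cycles at arbitrary level and prove their modularity. In Section 4 we state Theorem~\ref{T:key} and deduce the main theorems from it. Section 5 contains the proof of Theorem~\ref{T:key}. The appendix identifies the Galois representation in the cohomology.

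\subsection{Notation}
We fix an isomorphism $\C\cong\Ql$. Chow groups and motivic cohomology groups have coefficients in this field, and $\Frob_r$ denotes a geometric Frobenius element. The bilinear form of a quadratic form $Q$ is $[x,y]=Q(x+y)-Q(x)-Q(y)$. For a $k$-tuple $x$ of vectors we put $Q(x)=\frac12([x_i,x_j])_{i,j}$.

We write $\Sp$ for $\Sp_{2k}$, and $m(a)$, $n(b)$ for the usual elements of its Siegel parabolic. We put $\mathbf e(T\tau)=\exp(2\pi i\tr T\tau)$. The Weil representation of $\Sp(\Q_v)$ on Schwartz functions on $V_v^k$, for $V$ of dimension $2k$ and character $\chi$, satisfies
\[
m(a)\phi(x)=\chi_v(\det a)|\det a|_v^k\,\phi(xa),\qquad n(b)\phi(x)=\psi_v(\tr bQ(x))\,\phi(x),
\]
where $\psi$ is the standard additive character. We work in the setting of \S\ref{S:setting}, and put $n=2k-2$.

\section{Orthogonal Shimura varieties}

\subsection{Quadratic spaces}\label{S:spaces}
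By assumption (a), we can fix an odd prime $q\notin S\cup\{\ell\}$, split in $F$, such that $\rho(\Frob_q)$ has neither $1$ nor $-1$ as an eigenvalue.

Let $p\notin S\cup\{2,\ell\}$ be a prime inert in $F$. Let $V'$ be the space $V_0$ with its form multiplied by $p$, and let $\Gamma\subset V'_p$ be the lattice $L_{0,p}$. The spaces $V'_p$ and $V_{0,p}$ have the same discriminant and opposite Hasse invariants. Hence there is a quadratic space $V$ over $\Q$ of signature $(n,2)$ with
\[
V_p\cong V_{0,p},\qquad V(\A_f^p)\cong V'(\A_f^p).
\]
We fix these isomorphisms, and put $G=\GSpin(V)$ and $G'=\GSpin(V')$. Let $L\subset V$ be an even lattice which agrees with $L_0$ outside $S$. It may be arbitrarily small at $S$. Since $\chi(p)=-1$,
\begin{equation}\label{E:nonsplit}
L/pL\ \text{ has no totally isotropic subspace of dimension }k.
\end{equation}

\subsection{Integral models}\label{S:models}
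Embed $L$ primitively in an even unimodular lattice $L^\sharp$ of signature $(n^\sharp,2)$ with $n^\sharp\geq3k+4$. The orthogonal complement $\Lambda$ of $L$ is positive definite, and $L^\vee/L\cong\Lambda^\vee/\Lambda$. Let $K^\sharp\subset\GSpin(L^\sharp)(\widehat\Z)$ be a neat open subgroup which is maximal outside $q$. Let $\cM^\sharp$ be the smooth canonical model over $\Z[1/q]$ of the corresponding Shimura variety.

Let $X$ be the Shimura variety of $G$ of level $K=K^\sharp\cap G(\A_f)$, and let $\cX$ be the normalization of $\cM^\sharp$ in $X$. Away from $S$, the scheme $\cX$ is the smooth canonical model. There it has a compactification by a relative normal crossings divisor \cite{MP}. So the cohomology of $X_{\Qb}$ is unramified outside $S\cup\{q,\ell\}$, and agrees with that of $\cX_{\overline\FF_p}$.

For a connected $\cM^\sharp$-scheme $B$, let $\bL^\sharp(B)$ be the positive definite lattice of special endomorphisms of the Kuga--Satake abelian scheme \cite[\S4]{AGHMP}. If $B$ is an $\cX$-scheme, then $\Lambda\subset\bL^\sharp(B)$. This holds on $X$ by construction and extends to $\cX$ by normality. Put $\bL(B)=\Lambda^\perp$. Away from $S$ this is the usual lattice of special endomorphisms for $L$. We write $\omega$ for the line bundle of modular forms of weight one.

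\subsection{The supersingular locus}\label{S:ss}
We use the following facts from Howard and Pappas \cite{HP}. The supersingular locus of $\cX_{\overline\FF_p}$ is projective, of pure dimension $k-1=n/2$. The set $\fY$ of its irreducible components is, Hecke-equivariantly, a finite disjoint union of copies of
\[
G'(\Q)\backslash G'(\A_f)/K^pK'_p ,
\]
where $K'_p$ is the hyperspecial subgroup attached to $\Gamma$. Let $z$ be a geometric generic point of the component $Y$ indexed by $g_Y\in G'(\A_f)$. Then $\bL(z)_\Q=V'$, the lattice $\bL(z)\otimes\Z_p$ is $g_{Y,p}\Gamma$, and the level structure away from $p$ is given by $g_Y^p$.

For a function $f$ on $\fY$, put $Z_f=\sum_Y f(Y)\,Y$. When $X$ is a Hilbert modular surface, these are the Goren--Oort cycles of \cite{TX}.

\begin{prop}[Tian--Xiao, Xiao--Zhu]\label{P:XZ}
There is a non-empty, conjugation invariant, Zariski open subset $\Omega$ of the non-neutral component of $\rO_{2k}$, independent of $p$, with the following property. Suppose that $f$ has a non-zero component on which the spherical Hecke algebra of $G'(\Q_p)$ acts through a Satake parameter in $\Omega$. Then $Z_f\cdot Z_{f'}\neq0$ for some function $f'$ on $\fY$.
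\end{prop}

\begin{proof}
By \cite[Theorem 1.1.4 and \S\S1.2--1.4]{XZ}, the intersection pairing on these cycles is given by a matrix with entries in the spherical Hecke algebra at $p$. Its determinant vanishes only along a divisor defined by the roots of the dual group, which does not depend on $p$. The hypothesis $V_{\mu^*}^{\mathrm{Tate}_p}\ne0$ of that theorem holds, because Frobenius interchanges two opposite weights of the standard representation.

The theorem also assumes that the center is connected. To arrange this, replace $G$ by its product with a maximal torus, unramified at $p$, of its centralizer in the symplectic similitude group, as in \cite[Lemma 4.6.22]{KP}. The new datum is of Hodge type and has the same derived group. At a suitable level, the geometric special fiber of $\cX$ is open and closed in the new one, and we extend $f$ by zero. The action of the spherical Hecke algebra of $\mathrm{Spin}(V'_p)$ is unchanged. So are the images of the Satake parameters in the adjoint dual group, and the divisor above depends only on these.
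\end{proof}

We shrink $\Omega$ so that its elements have distinct eigenvalues. A prime $p\notin S\cup\{2,\ell\}$ is called \emph{admissible} if $\rho(\Frob_p)\in\Omega$. By (a), admissible primes have density one among inert primes.

Let $\TT$ be the spherical Hecke algebra of $G$ away from $S\cup\{2,p,q,\ell\}$. Let $\fm\subset\TT$ be the maximal ideal defined by $\pi$, viewed as a representation of $G'(\A)$.

\begin{prop}\label{P:cohomology}
The Galois representation $H^n(X_{\Qb},\Ql(k-1))/\fm$ is a direct sum of copies of $W$. Moreover $H^{i}(X_{\Qb},\Ql)_\fm=0$ for $i>n$.
\end{prop}

This follows from the congruence relation; see the appendix.

\section{Special cycles}

Throughout this section, $\cY$ is a regular separated scheme, flat and of finite type over $\Z[1/q]$, with a morphism $\cY\to\cX$ which is an isomorphism away from $S$. For general $k$ we will take $\cY=\cX[1/S]$. For $k=2$ we will take a resolution of singularities of $\cX$.

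\subsection{Definition of the cycle classes}
For a finite unramified morphism $Z\to\cY$, let $s(Z,\cY)$ be the Segre class of its normal cone. Put
\[
[Z]_k=\big\{c(\omega^{-1})^k\cap s(Z,\cY)\big\}_k ,
\]
the component of codimension $k$ in $\cY$; see \cite[\S6.1 and Chapter 20]{Fulton}. This is a class in the Chow group of $Z$. It depends only on the $\cY$-scheme $Z$, and its formation commutes with restriction to open subsets of $Z$. It is the fundamental class where $Z$ is a local complete intersection of codimension $k$.

Let $T\in\Sym_k(\Q)$ and $\mu\in(L^\vee/L)^k$, and choose $\lambda\in(\Lambda^\vee)^k$ in the class corresponding to $\mu$. Define $\cZ(T,\mu)\to\cY$ by
\[
\cZ(T,\mu)(B)=\big\{x\in\bL(B)_\Q^k\ :\ Q(x)=T,\ x+\lambda\in\bL^\sharp(B)^k\big\}.
\]
This does not depend on $\lambda$. It is open and closed in the pullback of a special cycle of $\cM^\sharp$, so it is finite and unramified over $\cY$. Let $\cC(T,\mu)\in\CH^k(\cY)$ be the image of $[\cZ(T,\mu)]_k$.

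\begin{prop}\label{P:modularity}
For every linear form $h$ on $\CH^k(\cY)$, the series
\[
F_{h,\mu}(\tau)=\sum_Th(\cC(T,\mu))\,\mathbf e(T\tau),\qquad\mu\in(L^\vee/L)^k,
\]
are the components of a holomorphic Siegel modular form of weight $k$ for the Weil representation attached to $L$.
\end{prop}

\begin{proof}
We refine the embedding trick used in \cite{HM}. To separate the cosets $\mu$, we let the level at $q$ vary.

For $a\ge0$, let $\Lambda_a\subset\Lambda$ and $L^\sharp_a\subset L^\sharp$ be the sublattices obtained by replacing $\Lambda_q$ with $q^a\Lambda_q$. Let $D_a$ be the discriminant group of $L^\sharp_a$. The discriminant group of $\Lambda_a$ is then $(\Lambda^\vee/\Lambda)\oplus D_a$. Howard and Madapusi define cycles $\cZ^\sharp(T,\nu)$ and classes $\cC^\sharp(T,\nu)$, for $\nu\in D_a^k$, on the model over $\Z[1/q]$ attached to $L_a^\sharp$. They prove that the generating series of these classes is a holomorphic Siegel modular form of weight $1+n^\sharp/2$ for the Weil representation of $L_a^\sharp$ \cite[Theorem F]{HM}. We view these classes on a finite \'etale cover of $\cM^\sharp$, pull them back to the induced cover of $\cY$, and take the normalized push-forward to $\cY$. Denote this operation by $\iota^*$.

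Since $n^\sharp\geq3k+4$, the cycle $\cZ^\sharp(T,\nu)$ has pure codimension $r=\operatorname{rank}T$. For $L^\sharp$ this is proved in \cite[\S3]{HM}, and the cycles for $L^\sharp_a$ are open and closed in pullbacks of cycles for $L^\sharp$. So $\cC^\sharp(T,\nu)=c_1(\omega^{-1})^{k-r}[\cZ^\sharp(T,\nu)]$ by \cite[Theorem C]{HM}. The cycle is open and closed in a fiber product of $r$ special divisors, each of which has normal bundle $\omega^{-1}$ by Grothendieck--Messing theory. It is thus a local complete intersection with normal bundle $(\omega^{-1})^{\oplus r}$. By \cite[Proposition 6.1 and Theorems 6.3, 6.4]{Fulton}, the pullback of $\cC^\sharp(T,\nu)$ is the class $[\ \cdot\ ]_k$ of the scheme-theoretic pullback of $\cZ^\sharp(T,\nu)$. Decomposing a tuple of special quasi-endomorphisms along $\bL(B)_\Q\oplus\Lambda_\Q$ gives
\[
\iota^*\cC^\sharp(T,\nu)=\sum_\mu\ \sum_{\lambda\in(\mu,\nu)+\Lambda_a^k}\cC(T-Q(\lambda),\mu).
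\]

Let $\Theta_a(\tau)$ be the matrix whose $(\nu,\mu)$-entry is $\sum_{\lambda\in(\mu,\nu)+\Lambda_a^k}\mathbf e(Q(\lambda)\tau)$, and let $F$ be the vector of formal series $F_{h,\mu}$. We have shown that $\Theta_aF$ is a holomorphic modular form for every $a$.

Fix $\tau_0$, and choose a representative $\lambda_\mu\in(\Lambda^\vee)^k$ of each $\mu$. Consider the square submatrix of $\Theta_a(\tau_0)$ whose rows are indexed by the classes of the $\lambda_\mu$ in $D_a^k$. As $a\to\infty$, it tends to the diagonal matrix with entries $\mathbf e(Q(\lambda_\mu)\tau_0)$. So it is invertible for large $a$. By Cramer's rule, $F$ is a quotient of convergent series whose denominator does not vanish at $\tau_0$.

Formal series supported on semi-definite matrices of bounded denominator form an integral domain. Hence these quotients, for varying $\tau_0$, define a single holomorphic function $\tilde F$. The transformation laws of $\Theta_a\tilde F$ and $\Theta_a$ give that of $\tilde F$, because $\Theta_a$ is generically injective for large $a$. By Koecher's principle, $\tilde F$ has a Fourier expansion supported on semi-definite matrices. Cancelling the denominator shows that this expansion is $F$.
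\end{proof}

\subsection{Adelic formulation}
Let $\cS_L$ be the space of Schwartz functions on $V(\A_f)^k$ spanned by the characteristic functions of the cosets $\mu+\widehat L^k$. We define $\cC(T,\phi)$ and $F_{h,\phi}$ for $\phi\in\cS_L$ by linearity. By Proposition~\ref{P:modularity}, $F_{h,\phi}$ defines an automorphic form $\bF_{h,\phi}$ on $\Sp(\Q)\backslash\Sp(\A)$, and
\begin{equation}\label{E:equivariance}
u\cdot\bF_{h,\phi}=\bF_{h,u\phi}\qquad\text{for }u\in\Sp(\widehat\Z).
\end{equation}
Here $u$ acts on automorphic forms by right translation. The Fourier coefficients of an adelic form will always mean those of the classical form obtained by restriction to $\Sp(\R)$. They determine the adelic form, by strong approximation.

Write $\phi=\phi^p\otimes\one_{L_p^k}$, and put $\phi'=\phi^p\otimes\one_{\Gamma^k}$, a function on $V'(\A_f)^k$. Let $\theta(\cdot,g;\phi')$ be the theta kernel for $\Sp\times\rO(V')$, with the Gaussian at infinity. For $Y\in\fY$ put $\theta_{Y,\phi}=\theta(\cdot,g_Y;\phi')$. If $\phi$ is the characteristic function of $\mu+\widehat L^k$, then by \S\ref{S:ss} the $T$-th Fourier coefficient of $\theta_{Y,\phi}$ counts the points of $\cZ(T,\mu)$ above a geometric generic point of $Y$. In particular, $\theta_{Y,\phi}$ depends only on the Galois orbit of $Y$.

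\section{Selmer groups of orthogonal motives}

\subsection{The Hecke operator at $p$}
Put $U=\Sp(\Z_p)$ and $U'=\delta U\delta^{-1}$, where $\delta=\mathrm{diag}(p^{-1}1_k,1_k)$. For a $U$-invariant vector $v$ in a representation of $\Sp(\Q_p)$, put
\[
\Tp v=p^{-k(k+1)/2}\sum_{u\in U'/(U\cap U')}u\,v .
\]
Up to conjugation by $\delta$, this is the classical operator $T(p)$. The next theorem is the main geometric input. It is proved in Section~\ref{Sec:computation}.

\begin{theorem}\label{T:key}
Let $\phi\in\cS_L$.
\begin{enumerate}
\item The average of $\phi'$ over $U$ is zero.
\item For every linear form $h$ on $\CH^k(\cY)$, we have
\[
\Tp\bF_{h,\phi}=\sum_Yh([Y])\,\theta_{Y,\phi},
\]
where $Y$ runs through the irreducible components of the supersingular locus of $\cY_{\FF_p}$.
\end{enumerate}
\end{theorem}

In the rest of this section we deduce the main theorems from it. We write $\langle\cdot,\cdot\rangle$ for the Petersson product on $\Sp(\Q)\backslash\Sp(\A)$.

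\begin{cor}\label{C:relation}
Let $\Phi$ be a $U'$-invariant cusp form whose average over $U$ is zero. Then
\[
\sum_Y\langle\theta_{Y,\phi},\Phi\rangle\,[Y]=0\qquad\text{in }\CH^k(\cY).
\]
\end{cor}

\begin{proof}
As $\Phi$ is $U'$-invariant, $\langle\Tp\bF_{h,\phi},\Phi\rangle$ is a multiple of $\langle\bF_{h,\phi},\Phi\rangle$. The latter vanishes, because $\bF_{h,\phi}$ is $U$-invariant. By Theorem~\ref{T:key}(2), every linear form $h$ kills the cycle.
\end{proof}

\begin{lemma}\label{L:theta}
One can choose $L$, $\phi\in\cS_L$, and $\Phi$ as in Corollary~\ref{C:relation}, such that the function $f(Y)=\langle\theta_{Y,\phi},\Phi\rangle$ on $\fY$ has a non-zero component along an automorphic representation of $\SO(V_0)(\A)$ which is everywhere locally $\rO(V_0)$-conjugate to $\pi$.
\end{lemma}

\begin{proof}
Let $\sigma$ be an automorphic representation of $\rO(V_0)(\A)$ whose restriction contains $\pi$. By the conservation relation \cite{SZ}, for each $v\in S$ at least one of $\sigma_v$ and $\sigma_v\otimes\det$ has a non-zero theta lift to $\Sp_{2k}$. Twisting $\sigma$ by $\det$ at an even number of places preserves automorphy. Moreover $\sigma_q\cong\sigma_q\otimes\det$, since the Satake parameter at $q$ has no eigenvalue $\pm1$. So we may assume that $\sigma_\infty$ is trivial, that $\sigma$ is unramified outside $S$, and that all its local lifts to $\Sp_{2k}$ are non-zero.

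The Satake parameter at $q$ has no eigenvalue $1$, so $\sigma_q$ does not lift to $\Sp_{2j}$ for $j<k$. The global lift of $\sigma$ to $\Sp_{2k}$ is therefore cuspidal. We apply the Rallis inner product formula of Gan, Qiu and Takeda \cite[\S11]{GQT}. It expresses the norm of the lift as $L(1,\sigma)$ times a product of normalized local zeta integrals. These are non-zero for unramified data, and they are not identically zero at any place where the local lift is non-zero. By assumption (b), some $f_0\in\sigma$, spherical outside $S$, has a non-zero lift with respect to a Schwartz function which equals $\one_{L_{0,r}^k}$ for $r\notin S$. We may take the Gaussian at infinity, because it generates the lift of the trivial representation.

Conjugation by $\delta\in\mathrm{GSp}_{2k}(\Q)$ turns the theta kernel of $V_0$ into that of $V'$. So, for $L$ small enough at $S$ and some $\phi\in\cS_L$, the form
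\[
\Phi=\int_{\rO(V')(\Q)\backslash\rO(V')(\A)}\theta(\cdot,g;\phi')f_0(g)\,dg
\]
is cuspidal and non-zero. It is $U'$-invariant, and its average over $U$ vanishes by Theorem~\ref{T:key}(1).

The integral of $g\mapsto\langle\theta(\cdot,g;\phi'),\Phi\rangle$ against $f_0$ is $\langle\Phi,\Phi\rangle\neq0$. So the integral over some coset $\SO(V')(\A)e$ is non-zero, where $e$ may be taken with components only in $S$. Replace $\phi$ by its translate under $e$, and shrink $L$ at $S$ if necessary. The lemma follows, since the contragredient of a representation of $\SO(V_{0,v})$ is $\rO(V_{0,v})$-conjugate to it.
\end{proof}

We replace $\pi$ by the representation in Lemma~\ref{L:theta}. This does not change $\rho$.

\begin{theorem}\label{T:Flach}
For every admissible prime $p$ there is a class $\kappa_p\in H^1(\Q,W(1))$, coming from $\CH^k(X,1)$, with the following properties.
\begin{enumerate}
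\item Its residue at $p$ is the image of a supersingular cycle, and spans $W^{\Frob_p=1}$.
\item It is unramified outside $S\cup\{p,\ell\}$, and it lies in $H^1_g$ at $\ell$.
\item If $k=2$, it is locally trivial at every $v\in S$ other than $\ell$, and it lies in $H^1_f$ at $\ell$ provided that $\ell\notin S\cup\{2\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $k>2$, let $\cY=\cX[1/S]$. If $k=2$, then $\cX$ has dimension three. In that case, by \cite{CP}, we can take for $\cY\to\cX$ a proper resolution which is an isomorphism over the regular locus. We write $H^i_{\cM}(\cdot,j)$ for the Adams eigenspace $K_{2j-i}^{(j)}$ of a regular scheme.

Let $f$ be as in Lemma~\ref{L:theta}. The cycle $Z_f$ is defined over $\FF_p$, and it vanishes in $\CH^k(\cY)$ by Corollary~\ref{C:relation}. The localization sequence
\[
H^{2k-1}_{\cM}(\cY[1/p],k)\longrightarrow\CH^{k-1}(\cY_{\FF_p})\longrightarrow\CH^k(\cY)
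\]
gives an element $c$ with boundary $Z_f$. Since $H^{n+1}(X_{\Qb},\Ql)_\fm=0$, the \'etale regulator of $c$ defines a class
\[
\kappa(c)\in H^1(\Q,H(1)),\qquad H=H^n(X_{\Qb},\Ql(k-1))/\fm .
\]
By \S\ref{S:models}, it is unramified outside $S\cup\{p,q,\ell\}$. Its residue at $p$ is, up to sign, the class of $Z_f$ in $H$.

This class is non-zero. Indeed, Proposition~\ref{P:XZ} applies to the $\fm$-component of $f$. As $\TT$ acts semisimply on functions on $\fY$, we may choose $f'$ such that $Z_f\cdot Z_{f'}\neq0$ and such that intersection with the compact cycle $Z_{f'}$ factors through $H$. By Proposition~\ref{P:cohomology}, there is then a Galois equivariant map $H\to W$ which does not kill $Z_f$. Let $\kappa_p$ be the image of $\kappa(c)$.

Since $\rho(\Frob_p)$ has distinct eigenvalues, (1) holds. The residue at $q$ lies in $W^{\Frob_q=1}=0$. At $\ell$, \'etale regulators take values in $H^1_g$ by \cite[Theorems A and B]{NN}. This proves (2).

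For (3), let $k=2$ and $v\in S\cup\{\ell\}$. The space $V$ has Witt index at most one, so all cusps are points. By \cite[Theorem 4.1.5]{MP}, which allows any level at $v$, the scheme $\cX_{\Z_{(v)}}$ has a toroidal compactification. Its completion along the boundary is that of a torus embedding over a finite normal $\Z_{(v)}$-scheme. Choose a sufficiently fine smooth projective cone decomposition. Then the compactification is regular along its boundary $D$, and each component of $D$ is a smooth family of genus zero curves over a semi-local Dedekind scheme. Gluing with $\cY_{\Z_{(v)}}$ gives a regular proper scheme $\overline\cY$ over $\Z_{(v)}$ and an exact sequence
\[
H^3_{\cM}(\overline\cY,2)\longrightarrow H^3_{\cM}(\cY_{\Z_{(v)}},2)\longrightarrow\CH_1(D).
\]
The vertical curves in $D$ are principal divisors on its components. So $\CH_1(D)$ embeds in $\CH_0(D_\Q)$, and the latter group is detected by the degrees at the cusps. Therefore an element of the middle group extends to $\overline\cY$ as soon as its class in $H^3(X_{\Qb},\Ql(2))$ vanishes.

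Choose $t\in\TT$ which is congruent to $1$ modulo $\fm$ and kills $H^3(X_{\Qb},\Ql)$. The element $t\cdot c|_X$ again extends to $\cY_{\Z_{(v)}}$. To see this, note that a Hecke correspondence prime to $v$ extends to a finite correspondence on $\cX_{\Z_{(v)}}$. By \cite{CP}, it is dominated by a regular scheme with the same generic fiber and with two proper maps to $\cY_{\Z_{(v)}}$. Pull back and push forward in $K$-theory along these maps, and project to weight two.

Thus $t\cdot c|_X$ extends to $\overline\cY$, and it defines the same class $\kappa(c)$. If $v\neq\ell$, proper base change gives
\[
H^3(\overline\cY_{\Z_v},\Ql(2))=H^3(\overline\cY_{\FF_v},\Ql(2)).
\]
This group vanishes, because $H^i(\overline\cY_{\overline\FF_v},\Ql(2))$ has negative weights for $i\leq3$. So $\kappa_p$ is trivial at $v$. If $v=\ell\notin S$, then $\overline\cY$ is smooth and projective, and the regulator lies in $H^1_f$ by Nizio\l's theorem \cite{Niziol}.
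\end{proof}

\begin{lemma}\label{L:Chebotarev}
Let $s\in H^1(\Q,W)$ be unramified almost everywhere. If $s$ is locally trivial at every admissible prime, then $s=0$.
\end{lemma}

\begin{proof}
A cocycle representing $s$ defines a homomorphism $(s,\rho):\Gal_\Q\to W\rtimes\rO(W)$. The Zariski closure of its image surjects onto $\rO(W)$, and it meets $W$ in $0$ or $W$. In the first case it is a Levi subgroup, hence conjugate to $\rO(W)$, and $s=0$.

In the second case the image is dense. It then meets the non-empty Zariski open set of pairs $(w,g)$ with $g\in\Omega$ and $w\notin(g-1)W$. By Chebotarev's theorem, $s$ is locally non-trivial at some admissible prime, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:general}}\label{S:proof general}
Let $s$ lie in the kernel of the localization map, and let $p$ be admissible. Since $W$ is self-dual, global reciprocity gives
\[
\sum_v\langle s_v,\kappa_{p,v}\rangle_v=0 .
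\]
For $v\notin S\cup\{p,\ell\}$ both classes are unramified, so the term vanishes. For $v\in S$ different from $\ell$, we have $s_v=0$. The representation $W$ occurs in the cohomology of $X$, so it is de Rham. Hence $H^1_e$ and $H^1_g$ annihilate each other \cite[Proposition 3.8]{BK}, and the term at $\ell$ vanishes.

Only the term at $p$ remains. By Theorem~\ref{T:Flach}(1), it follows that $s(\Frob_p)$ is orthogonal to $W^{\Frob_p=1}$. So $s(\Frob_p)\in(\Frob_p-1)W$, which means $s_p=0$. Lemma~\ref{L:Chebotarev} now gives $s=0$. \qed

\subsection{Proof of Theorem~\ref{T:Asai}}
Let $B_0$ be the quaternion algebra over $\Q$ ramified at infinity and at one prime which ramifies in $F$. Then $B=B_0\otimes F$ is ramified exactly at the two archimedean places. Let $V_0\subset B$ be the subspace on which the main involution agrees with Galois conjugation, equipped with the reduced norm. It is positive definite, has discriminant field $F$, and has a self-dual lattice at $\ell$. Moreover
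\[
\SO(V_0)=\{b\in\mathrm{Res}_{F/\Q}B^\times:\mathrm{Nrd}(b)\in\mathbb G_m\}/\mathbb G_m .
\]

Take a form in the Jacquet--Langlands transfer of $\pi$ to $B^\times$ which is spherical at $\ell$. By weak approximation at $\ell$, a translate of it by an element prime to $\ell$ is non-zero at the identity. Its restriction yields an automorphic representation of $\SO(V_0)(\A)$ as in \S\ref{S:setting}, for some set $S$ not containing $\ell$. The standard representation of $\rO_4$ pulls back to the Asai representation, so the attached Galois representation is $W=\As(\rho_\pi)(1)$.

As $\pi$ is not CM, the projective image of $\rho_\pi$ is Zariski dense in $\mathrm{PGL}_2$. As $\pi$ is not a twist of its conjugate, Goursat's lemma gives assumption (a). The Asai transfer of $\pi$ to $\GL_4$ is cuspidal \cite{Ram}, which gives (b).

Part (1) is now Theorem~\ref{T:Flach}. By Theorem~\ref{T:Flach}(3), the argument of \S\ref{S:proof general} applies to every $s\in H^1_f(\Q,W)$, so this group vanishes. The Poitou--Tate formula for Selmer groups then gives
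\[
\dim H^1_f(\Q,W(1))=\dim D_{\mathrm{dR}}(W(1))/\Fil^0-\dim H^0(\R,W(1))=3-2=1 .
\]

Finally, the completed $L$-function is finite and non-zero at $s=1$ by \cite{JS}, hence also at $s=0$. Its archimedean factor $\Gamma_\C(s+1)\Gamma_\R(s)\Gamma_\R(s+1)$ is finite at $s=1$ and has a simple pole at $s=0$. This gives the orders of vanishing. \qed

\section{Computation of the Hecke translate}\label{Sec:computation}

We now prove Theorem~\ref{T:key}. In general the supersingular components occur in special cycles with complicated multiplicities. We compute only those Fourier coefficients for which the multiplicities are one, and then show that these coefficients determine the form.

\subsection{Coset representatives}
Put $M=\Z_p^k$. We view a $k$-tuple $x$ as a linear map on $M[1/p]$. For each lattice $M'$ with $M\subset M'\subset p^{-1}M$, write $[M':M]=p^j$ and
\[
\epsilon(M')=(-1)^jp^{j(j-1)/2}.
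\]
This is the M\"obius function of the lattice of subspaces of $p^{-1}M/M$. So, for $M\subsetneq M''\subset p^{-1}M$,
\begin{equation}\label{E:Mobius}
\sum_{M\subset M'\subset M''}\epsilon(M')=0 .
\end{equation}
Choose $a=a_{M'}\in\GL_k(\Z[1/p])$ with $\det a>0$ and $aM=M'$.

The set $U'/(U\cap U')$ is the Lagrangian Grassmannian of $\FF_p^{2k}$. Decompose it into orbits under the unipotent radical of the Siegel parabolic. This shows that $U'U/U$ is represented by elements $n(b)m(a_{M'})$, where for each $M'$ the matrix $b$ takes $p^{(k-j)(k-j+1)/2}$ values in $p^{-1}\Sym_k(\Z_p)$. Since $\chi(p)=-1$, we have
\begin{equation}\label{E:weight}
p^{-k(k+1)/2}\cdot p^{(k-j)(k-j+1)/2}\cdot\chi_p(\det a)|\det a|_p^k=\epsilon(M').
\end{equation}

\subsection{Proof of Theorem~\ref{T:key}(1)}
The function $\Tp\one_{L_p^k}$ is $U'$-invariant, so it is supported on tuples $x$ with $Q(x)\equiv0\bmod p$. By \eqref{E:weight}, its value at such a tuple is the sum of the $\epsilon(M')$ with $x(M')\subset L_p$. If $x(M)\not\subset L_p$, this sum is empty. Otherwise $x$ is not injective modulo $p$, by \eqref{E:nonsplit}, and the sum vanishes by \eqref{E:Mobius}.

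Thus $\one_{L_p^k}$ has average zero over $U'=\delta U\delta^{-1}$. The group $\delta^{-1}U\delta$ is conjugate to $U'$ by the Weyl element $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in U$. So the average over $\delta^{-1}U\delta$ vanishes too. Conjugating by $\delta$ carries the Weil representation of $V_p=V_{0,p}$ to that of $V'_p$, and proves (1). \qed

\medskip
For (2), we may assume that $\phi$ is the characteristic function of $\mu+\widehat L^k$. Fix $T\equiv0\bmod p$ and put $Z=\cZ(T,\mu)$. Let $Z_{M'}\subset Z$ be the closed subscheme on which the quasi-endomorphisms in $x(M')$ are $p$-integral. The map $x\mapsto xa$ identifies it with $\cZ({}^taTa,\mu a)$.

\begin{lemma}\label{L:coefficient}
The $T$-th Fourier coefficient of $\Tp\bF_{h,\phi}$ is the value of $h$ on the image in $\CH^k(\cY)$ of
\[
\alpha=\sum_{M'}\epsilon(M')\,[Z_{M'}]_k .
\]
\end{lemma}

\begin{proof}
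The elements $n(b)$ at $p$ do not change the $T$-th coefficient, since $T\equiv0\bmod p$. Write $m(a)_p$ as the product of the rational element $m(a)$, of $m(a^{-1})_\infty$, and of $m(a^{-1})^p\in\Sp(\widehat\Z^p)$. By \eqref{E:equivariance} and the product formula, the $T$-th coefficient of $m(a)_p\bF_{h,\phi}$ is
\[
\chi_p(\det a)|\det a|_p^k\ h\big(\cC({}^taTa,\mu a)\big).
\]
Now apply \eqref{E:weight}.
\end{proof}

For $k=2$, the geometry in the next lemma goes back to Kudla and Rapoport \cite{KR}.

\begin{lemma}\label{L:local}
Assume that $\det(T/p)$ is a $p$-adic unit.
\begin{enumerate}
\item The non-supersingular locus of $Z_{\FF_p}$ has dimension at most $k-2$.
\item Let $\eta\in Z$ lie above the generic point of a supersingular component. Then $Z$ is reduced at $\eta$, and $\eta$ is a generic point of $Z$. Moreover $\eta\notin Z_{M'}$ for $M'\neq M$.
\end{enumerate}
\end{lemma}

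\begin{proof}
We first recall the deformation theory \cite[\S4]{AGHMP}. Let $z$ be a point of $\cX$ with values in an algebraically closed field $\Bbbk$ of characteristic $p$, and let $\WW$ be the ring of Witt vectors of $\Bbbk$. The crystalline realization $\bH$ of $L$ at $z$ is a self-dual $\WW$-lattice, with a Frobenius $\varphi$ on $\bH[1/p]$. The lattice $\bL(z)\otimes\Z_p$ is saturated in $\bH^{\varphi=1}$. Let $e\in\bH$ be an isotropic vector lifting a generator of the Hodge line, and let $e_1,\dots,e_n$ lift a basis of $e^\perp/\WW e$. The completed local ring of $\cX_\WW$ at $z$ is $\WW[[t_1,\dots,t_n]]$, with maximal ideal $\fn$. The coordinates can be chosen so that the deformation locus of $y\in\bL(z)$ has an equation congruent modulo $\fn^2$ to
\[
d(y)=[y,e]+\sum_it_i[y,e_i].
\]

(1) Let $z$ be the image of a geometric generic point of a non-supersingular component of $Z_{\FF_p}$. Let $N\subset\bL(z)$ be the saturation of the span of $x$; it has rank $k$. By the Newton--Hodge decomposition \cite[Theorem 1.6.1]{Katz}, $\bH^{\varphi=1}\otimes\WW$ is an orthogonal direct summand of $\bH$, and the Hodge line lies in the reduction of its complement. So the equations for a basis of $N$ are linearly independent modulo $(p,\fn^2)$. The special cycle defined by this basis therefore has special fiber of dimension $n-k=k-2$ at $z$. Hence the closure of $z$ has dimension at most $k-2$.

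(2) Let $z$ be the image of a geometric point above $\eta$, and identify $\bH^{\varphi=1}=\bL(z)\otimes\Z_p$ with $\Gamma$. The form $Q/p$ is self-dual both on $\Gamma$ and on $x(M)$. So $x(M)$ is a direct summand of $\Gamma$, which proves the last assertion.

We have $\Gamma_\WW\subset\bH\subset p^{-1}\Gamma_\WW$. The lattice
\[
\bH'=\WW p^{-1}e+\{y\in\bH:[y,e]\in p\WW\}
\]
is $\varphi(\bH)$ or $\varphi^{-1}(\bH)$, depending on the normalization of $\varphi$. It satisfies the same inclusions, so $e\in\Gamma_\WW$. Therefore $d$ induces a $\Bbbk$-linear map $\Gamma\otimes\Bbbk\to\fn/\fn^2$. An element of $\Gamma_\WW$ maps to zero if and only if it has the form $ce+py$ with $y\in\bH$ and $[y,e]\in p\WW$. So the kernel is the $k$-dimensional subspace $\cK=p\bH'/p\Gamma_\WW$.

Since $\bH'^{\,\varphi=1}=\Gamma$, the subspace $\cK$ is strictly characteristic in the sense of Ogus. By \cite[\S3]{Ogus}, there is a vector $u$ whose Frobenius iterates span $\Gamma\otimes\Bbbk$ and such that $u,\varphi u,\dots,\varphi^{k-1}u$ is a basis of $\cK$. The iterates of $u$ span the $k$-dimensional quotient $(\Gamma/x(M))\otimes\Bbbk$, so the first $k$ of them already do. Hence $\cK$ meets $x(M)\otimes\Bbbk$ trivially, and $d(x_1),\dots,d(x_k)$ are linearly independent in $\fn/\fn^2$.

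It follows that $Z_\WW$ is regular of dimension $n+1-k=k-1$ at this point. It contains the base change of the closure of $\eta$, which has the same dimension. So the two agree there.
\end{proof}

\begin{prop}\label{P:unit coefficients}
If $\det(T/p)$ is a $p$-adic unit, the two sides of Theorem~\ref{T:key}(2) have the same $T$-th Fourier coefficient.
\end{prop}

\begin{proof}
We regard $\alpha$ as a class of dimension $k-1$ on $Z$. On $Z[1/p]$, the $p$-integrality of a quasi-endomorphism is detected by its $p$-adic \'etale realization. So each $Z_{M'}[1/p]$ is open and closed in $Z[1/p]$. A connected component lies in $Z_{M'}$ exactly when $M'\subset M''$, where
\[
M''=\{m\in p^{-1}M:x(m)\in L_p\}.
\]
By \eqref{E:nonsplit}, $M''\neq M$. So $\alpha$ vanishes on $Z[1/p]$ by \eqref{E:Mobius}. This includes the fibers above $S$, because $[\ \cdot\ ]_k$ depends only on the underlying $\cY$-scheme.

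Therefore $\alpha$ is represented by a cycle on $Z_{\FF_p}$. By Lemma~\ref{L:local}(1), it is a combination of the closures of the points $\eta$ in Lemma~\ref{L:local}(2). Restricting to a small neighbourhood of $\eta$ shows that each has coefficient one. Since $Z\to\cY$ is unramified, the image of $\alpha$ is $\sum_Yr_Y[Y]$, where $r_Y$ is the number of points of $Z$ above a geometric generic point of $Y$. This number is the $T$-th coefficient of $\theta_{Y,\phi}$. We conclude by Lemma~\ref{L:coefficient}.
\end{proof}

The proof of the next lemma is a simple case of the induction on Fourier--Jacobi coefficients used by B\"ocherer and Das \cite{BD}.

\begin{lemma}\label{L:Fourier}
Let $\Psi=\sum_Tc(T)\mathbf e(T\tau)$ be a non-zero holomorphic Siegel modular form of genus $g$ and weight $w\in\frac12\Z$, on a congruence subgroup of level prime to $p$. If $w>(g-1)/2$, then $c(T)\neq0$ for some $T$ whose determinant is a $p$-adic unit.
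\end{lemma}

\begin{proof}
Suppose first that $c(T)=0$ unless $T\equiv0\bmod p$. The adelic form attached to $\Psi^4$ is then invariant under $\Sp_{2g}(\Z_p)$ and under $n(p^{-1}\Sym_g(\Z_p))$. These subgroups generate $\Sp_{2g}(\Q_p)$. By strong approximation the form is constant, which is impossible in positive weight.

So $c(T)\ne0$ for some $T\not\equiv0\bmod p$. This proves the lemma for $g=1$. In general, as $p$ is odd, we may assume after applying an element of $\GL_g(\Z)$ that $m=T_{11}$ is a $p$-adic unit. The Fourier--Jacobi coefficient of $\Psi$ of index $m$ is then non-zero. The components of its theta decomposition \cite{Ziegler} are Siegel modular forms of genus $g-1$, weight $w-\frac12$, and level prime to $p$. Their Fourier coefficients are the $c(T)$ with $T_{11}=m$, placed at the indices
\[
T'=T_{22}-m^{-1}T_{21}T_{12}.
\]
Since $\det T=m\det T'$, we conclude by induction on $g$.
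\end{proof}

\subsection{End of the proof of Theorem~\ref{T:key}(2)}
The difference of the two sides is a holomorphic form of weight $k$ which is $U'$-invariant. Let $\Psi(\tau)$ be the corresponding classical form. Then $\Psi(\tau/p)$ has level prime to $p$. By Proposition~\ref{P:unit coefficients}, its Fourier coefficients vanish at every index whose determinant is a $p$-adic unit. Lemma~\ref{L:Fourier} gives $\Psi=0$. \qed

\appendix
\section{Cohomology of orthogonal Shimura varieties}

We prove Proposition~\ref{P:cohomology}. The following lemma is a variant of Nekov\'a\v r's semisimplicity criterion \cite{Nek}.

\begin{lemma}\label{L:isotypic}
Let $H$ be a finite-dimensional continuous $\Ql$-representation of $\Gal_\Q$. Assume that the action of each $\gamma\in\Gal_\Q$ on $H$ is killed by the characteristic polynomial of $\rho(\gamma)$. Then $H$ is a direct sum of copies of $W$.
\end{lemma}

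\begin{proof}
The same identity holds on the Zariski closure of the image of $\Gal_\Q$ in $\rO(W)\times\GL(H)$. So the kernel $R$ of its projection to $\rO(W)$ is unipotent, and the closure is $R\rtimes\rO(W)$.

Every weight of the Levi factor on $H$ is a weight of $W$. Hence $H\cong W^{\oplus a}\oplus(W\otimes\det)^{\oplus b}$ as a representation of this factor. A general element of determinant $-1$ has an eigenvalue whose negative is not an eigenvalue, so $b=0$.

Every irreducible constituent of $W\otimes W$ has a non-zero vector of weight zero. So if $R\neq1$, then $R$ contains an element $u\neq1$ commuting with a maximal torus of $\rO(W)$. For a general element $t$ of this torus, $tu$ is not semisimple on $H$. But it is killed by a separable polynomial, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{P:cohomology}}
We use the Eichler--Shimura relation for Shimura varieties of Hodge type \cite{Wu}. For almost all primes $r$, it says that $\Frob_r$ on $H^i(X_{\Qb},\Ql(n/2))$ is killed by the polynomial in $\TT[x]$ whose Satake transform is the characteristic polynomial in the standard representation. The relation for compact supports is equivalent to this one by Poincar\'e duality.

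Modulo $\fm$, this polynomial is the characteristic polynomial of $\rho(\Frob_r)$. By Chebotarev's theorem and Lemma~\ref{L:isotypic}, each graded piece of the $\fm$-adic filtration of $H^i(X_{\Qb},\Ql(k-1))_\fm$ is a sum of copies of $W$. This proves the first assertion. For $i>n$, all Frobenius weights on this space are positive, whereas $\det W$ has finite order. So the space vanishes. \qed

\end{document}
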